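\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\rd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\begin{center}
{\Large\bf Lamb's vortex pair is unstable modulo rigid motions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}

We prove that Lamb's circular vortex pair is a nonlinearly unstable solution of the planar Euler equations, even after all translations and rotations are factored out. The initial vorticities are smooth, compactly supported and arbitrarily close to Lamb's in $L^1\cap L^\infty$, yet the impulse carried by the pair changes by a fixed amount. More generally, every piecewise constant pair that satisfies Kelvin's energy criterion can be made to drift along its whole branch of such pairs. In particular, the distance between two well-separated patches can be driven to any other large value. The mechanism is a form of Arnol$'$d diffusion, in which the pair repeatedly exchanges energy with two weak and distant vortices.

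\section{Introduction.}

A steady vortex pair is a travelling wave of the planar Euler equations whose two counter-rotating cores are mirror images of each other. The classical examples are Lamb's circular pair \cite{Lamb} and the pairs of uniform patches of Deem \& Zabusky \cite{DZ} and Pierrehumbert \cite{Pi}.

Burton, Nussenzveig Lopes \& Lopes Filho \cite{BNL} turned Kelvin's energy principle \cite{Kelvin} into an orbital stability theorem for such pairs. Their perturbations keep the mirror symmetry and have one sign on each side of the axis. Under these two restrictions the theory now covers prescribed impulse \cite{Bu}, individual concentrated pairs \cite{CQZZ} and Lamb's pair \cite{AC,ACJ}. For Lamb's pair the sign restriction was recently removed by Abe, Choi, Jeong \& Qin \cite{ACJQ}.

The symmetry restriction has remained. Without it one must at least factor out rotations, since Chaplygin's slightly unbalanced pairs travel in circles \cite{MvH}. Li, Song \& Zhou \cite{LSZ} proved that Lamb's pair is spectrally stable to general perturbations. Numero \& Ventura \cite{NV} showed that the linearized flow grows at most quadratically, and traced the growth to drift along the family generated by the symmetries. These results point towards nonlinear stability modulo symmetries, which is stated as an open problem in \cite{ACJQ,LSZ,NV}; see also \cite{Pr} for a numerical study. We show that, for perturbations small in $L^1\cap L^\infty$, the answer is negative.

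The construction is as follows. We give the pair a tiny net circulation, so that it runs round a very large circle. Close to this circle we put a \emph{rotor}, made of two weak like-signed patches, each of circulation $\kappa$, at a large distance $d$ from each other. At each passage the pair changes $d$ slightly, in a direction determined by the phase of the rotor. The loop is so long that this change completely resets the phase at the next passage, so the initial phase can be chosen to make $d$ increase every time. The rotor's energy is essentially $-\frac{\kappa^2}{2\pi}\log d$. However small $\kappa$ is, it can therefore change by any prescribed amount, and the pair must take up the difference.

This is diffusion in the sense of Arnol$'$d \cite{Ar}, in the strongly kicked regime of Chirikov \cite{Ch} and Aubry \& Abramovici \cite{AA}. Chaotic scattering of point vortex pairs goes back to \cite{EA}, and Fan, Guo \& Luo \cite{FGL} have transferred a four-vortex drift to patches in order to obtain diameter growth. Our problem differs in that the pair is fixed and is not close to point vortices. The main difficulty is to show that its infinitely many internal modes stay unexcited throughout the process. For this we build a slow manifold of high order, in the spirit of \cite{Ga,DPMW,Mac}, and control the distance from it by an adiabatic invariant, as is done in finite dimensions in \cite{BH}. The invariant comes from Nenciu's superadiabatic projections \cite{Ne}, constructed with the filter of Hastings \& Wen \cite{HW}. High norms are handled by straightening the flow along the contours, a device familiar from KAM theory for patches \cite{BHM}.

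\section{Notation and Definitions.}

We identify $\bbR^2$ with $\mathbb C$, write $B_R$ for the disc of radius $R$ about $0$, and put $B=B_1$. Let $G(x)=-\frac1{2\pi}\log|x|$ and $\GG\omega=G*\omega$. The vorticity equation is
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(\partial_2\psi,-\partial_1\psi),\qquad\psi=\GG\omega .
\end{equation}
Bounded, compactly supported data have a unique global solution \cite{MB}. It conserves the circulation $\int\omega$, the impulse $\int x\,\omega$, the angular impulse $\int|x|^2\omega$ and the energy $E(\omega)=\frac12\int\omega\,\GG\omega$.

Let $j=3.8317\ldots$ be the first positive zero of $J_1$. In polar coordinates $(r,\phi)$, Lamb's pair is $\omega_L=j^2\Psi_L1_B$, where
\[
\Psi_L=\GG\omega_L-x_2=-\frac{2J_1(jr)}{jJ_0(j)}\sin\phi\quad(r\le1),\qquad \Psi_L=\Big(\frac1r-r\Big)\sin\phi\quad(r\ge1).
\]
It travels at unit speed, $\int x_2\omega_L=2\pi$ and $\int\omega_L^2=2\pi j^2$.

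A \emph{step function} is a finite sum $\sum\gamma_k1_{D_k}$ with non-zero \emph{jumps} $\gamma_k$, whose \emph{contours} $\Gamma_k=\partial D_k$ are disjoint smooth Jordan curves. The flow preserves this class \cite{Che,BC}. Two step functions are \emph{$\delta$-near} if corresponding jumps, and corresponding contours in the $C^1$ sense, differ by less than $\delta$. A function is \emph{symmetric} if it is odd in $x_2$ and even in $x_1$.

\begin{definition}
A \emph{step pair} is a symmetric step function $\zeta$ with $P:=\int x_2\zeta>0$ such that, for some speed $W>0$, the function $\Psi=\GG\zeta-Wx_2$ is constant on each $\Gamma_k$, with $\gamma_k\partial_n\Psi<0$ there. For normal displacements $\eta_k$ with $\int_{\Gamma_k}\eta_k\rd l=0$, let $\sigma$ be the measure $\sum\gamma_k\eta_k\rd l$ and put
\[
Q(\eta)=\sum|\gamma_k|\int_{\Gamma_k}|\nabla\Psi|\,\eta_k^2\rd l-\int\GG\sigma\rd\sigma .
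\]
The pair is \emph{Kelvin-stable} if $Q(\eta)>0$ whenever $\int x\rd\sigma=0$ and $\eta$ is not an infinitesimal translation of the whole pair. A \emph{branch} is a smooth family $\zeta_P$ of Kelvin-stable step pairs, parametrized by $P$, with fixed jumps and fixed areas $|D_k|$.
\end{definition}

The form $-Q$ is the second variation of $E-W\int x_2\omega$ among rearrangements, and no symmetry is imposed on $\eta$. Translations lie in its kernel. Along a branch, $\frac{\mathrm d}{\mathrm dP}E(\zeta_P)=W$.

Our main result is the following.

\begin{theorem}\label{thm1}{\bf (Instability Theorem.)}
There is $c_*>0$ with the following property. For every $\delta>0$ there is $\omega_0\in C_c^\infty(\bbR^2)$, with the same circulation and impulse as $\omega_L$, such that
\[
\|\omega_0-\omega_L\|_{L^1}+\|\omega_0-\omega_L\|_{L^\infty}<\delta,\qquad|\operatorname{supp}\omega_0|<\pi+\delta,
\]
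and there is $T>0$ at which the solution of \eqref{euler} satisfies
\[
\|\omega(T)-\omega_L\circ R\|_{L^p}\ge c_*
\]
for every rigid motion $R$ of the plane and every $1\le p\le\infty$.
\end{theorem}

It is deduced from a general statement about step pairs.

\begin{theorem}\label{thm2}{\bf (Drift Theorem.)}
Let $\zeta_P$, $P_0\le P\le P_1$, be a branch and let $\delta>0$. There are $T>0$ and a solution $\omega=\omega^a+\omega^b$ of \eqref{euler}, each summand being a step function transported by the flow, such that:

\noindent{\rm(i)} $\omega^b$ consists of two patches whose vorticity and total area are less than $\delta$, and whose distance from $\omega^a$ exceeds $1/\delta$ on $[0,T]$;

\noindent{\rm(ii)} $\omega^a(0)$ is $\delta$-near to $\zeta_{P_0}$;

\noindent{\rm(iii)} $\omega^a(T)$ is $\delta$-near to a rigid motion of $\zeta_{P_1}$.

\noindent The same is true with $P_0$ and $P_1$ exchanged.
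\end{theorem}

\begin{theorem}\label{thm3}{\bf (Patch Pairs.)}
There is $P_*$ such that the nearly circular pairs of patches of vorticity $\pm1$ and area $\pi$, with $P\ge P_*$, form a branch. Hence any one of them can be carried to any other in the sense of Theorem \ref{thm2}.
\end{theorem}

\noindent{\bf Remarks.} The pairs in Theorem \ref{thm3} are the concentrated patch pairs of \cite{HM,CQZZ}, to which the symmetric stability theory of \cite{BNL} applies. Every Kelvin-stable pair is spectrally stable to all displacements of its contours (Lemma \ref{lin}), so the instability is purely nonlinear.

\section{The slow manifold.}

Near a smooth Jordan curve we use area- and orientation-preserving coordinates $(h,\theta)\in(-h_0,h_0)\times\bbT$, in which the curve is $h=0$ and $h>0$ outside. Nearby curves enclosing the same area are graphs $h=\xi(\theta)$ of mean zero. We write $H^s$ for the Sobolev space of tuples of such functions, one for each contour, and $\|\cdot\|_s$ for its norm.

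\begin{lemma}\label{smooth}
Let $s\ge2$ and let $z\in H^s(\bbT;\mathbb C)$ be a positively oriented embedding. The velocity $u(z(\cdot))$ induced by the enclosed patch belongs to $H^s(\bbT)$ and depends smoothly on $z$.
\end{lemma}

\begin{proof}
Take unit vorticity, let primes denote evaluation at $\theta'$, and put $g=\bar z_\theta/z_\theta$. Then
\[
\bar u(z(\theta))=\frac1{4\pi}\int\frac{\bar z'-\bar z}{z'-z}\,z'_\theta\rd\theta',\qquad
\partial_\theta\big[\bar u(z(\theta))\big]=\frac{z_\theta}{4\pi}\int(g'-g)\frac{z_\theta'}{z'-z}\rd\theta' .
\]
By Fourier series, $z\mapsto\Delta=(z'-z)/(e^{i\theta'}-e^{i\theta})$ is bounded and linear into the algebra $H^{s-1/2}(\bbT^2)$. Also $\Delta$ has a single-valued logarithm. The last integral equals a bounded Fourier multiplier applied to $g$, minus $\int g'_\theta\log\Delta\rd\theta'$. Both terms depend smoothly on $z$ in $H^{s-1}(\bbT)$.
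\end{proof}

The contours of a step pair are tangent to the relative velocity, which does not vanish on them. Hence bounds in $C^{1,\alpha}$ for disjoint steady contours, together with a lower bound for $|\nabla\Psi|$ on them, give bounds in every $H^s$. The first step of this bootstrap uses \cite[Chapter 8]{MB}, and the others use Lemma \ref{smooth}.

\begin{lemma}\label{ift}
Every Kelvin-stable step pair lies in the interior of a branch.
\end{lemma}

\begin{proof}
Among symmetric configurations, solve for $(\xi,W)$ the equations stating that $\Psi$ is constant on each contour and that $\int x_2\omega=P$. They are smooth by Lemma \ref{smooth}, and their linearization is Fredholm of index zero. An element $(\eta,\dot W)$ of its kernel has $\int x\rd\sigma=0$ and $Q(\eta)=0$. So $\eta$ is a translation and vanishes by symmetry, and then $\dot W=0$. The implicit function theorem applies. Kelvin stability is an open condition, because $Q$ is a positive multiplication operator plus a compact one.
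\end{proof}

Fix a branch defined on a compact interval $\mathcal I$ whose interior contains $[P_0,P_1]$. Fix also $\kappa>0$ and $d_*>1$. Constants may depend on these data.

The pair $\omega^a$ will be close to the image of $\zeta_P$ under $x\mapsto X+e^{i\beta}x$. We add $m/|D_1|$ to its first jump, so that its circulation is $m$. The rotor $\omega^b$ consists of two patches of vorticity $\sqrt\kappa$ and area $\sqrt\kappa$, close to discs centred at $z_\pm=z_0\pm\frac12de^{i\alpha}$. Put $y=(X,\beta,P,z_+,z_-)$ and $\rho=|X-z_0|$. For a small parameter $\epsilon$ define
\[
\Lambda=(P,\ \epsilon d,\ \beta-\alpha,\ q,\ m/\epsilon),\qquad q=\frac{e^{i\alpha}}{\epsilon(X-z_0)} .
\]
We restrict $\Lambda$ to the compact set $\KK$ on which $P\in\mathcal I$, $\frac12\le\epsilon d\le2d_*$, $|q|\le1/(4d_*)$ and $0\le m/\epsilon\le1$. The velocity of $y$ is measured by
\[
\nu=(e^{-i\beta}\dot X,\ \dot\beta,\ \dot P,\ e^{-i\alpha}\dot z_+,\ e^{-i\alpha}\dot z_-)\in\bbR^8 .
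\]
Then $\dot\Lambda=\mathcal B(\Lambda,\epsilon)\nu$, where $\mathcal B$ is smooth up to $\epsilon=0$. For instance, $\dot q=i\dot\alpha q-\epsilon q^2e^{-i\alpha}(\dot X-\dot z_0)$. If $\nu^0=(W(P),0,0,0,0)$, then $\mathcal B(\Lambda,0)\nu^0=0$.

Choose coordinates $(h,\theta)$ near the contours of $\zeta_P$, smoothly in $P$, and move them by $x\mapsto X+e^{i\beta}x$. Near the discs use area-preserving polar coordinates, moved by $x\mapsto z_\pm+e^{i\alpha}x$. Enclosed areas do not depend on $y$, so the $k$th chart moves with a single-valued stream function $\nu\cdot\chi_k$. For any choice of $y(t)$, equation \eqref{euler} becomes
\begin{equation}\label{graph}
\partial_t\xi=F(\xi,\nu;\Lambda,\epsilon),\qquad F_k=\partial_\theta\big[(\psi-\nu\cdot\chi_k)(\xi_k(\theta),\theta)\big]=a_k-v_k\partial_\theta\xi_k .
\end{equation}
Here $a_k$ and $v_k$ are the $h$- and $\theta$-components of the velocity relative to the chart.

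If $x=X+e^{i\beta}p$ and $x'=z_\pm+e^{i\alpha}p'$, then
\[
\frac{x-x'}{X-z_0}=1\mp\tfrac12q\,\epsilon d+\epsilon q\,(e^{i(\beta-\alpha)}p-p'),
\]
and there is a similar formula for two points on different rotor patches. Together with Lemma \ref{smooth}, this shows that $a_k$ and $v_k$ are smooth $H^s(\bbT)$-valued functions of $(\xi,\nu,\Lambda,\epsilon)$, up to $\epsilon=0$, and are affine in $\nu$. At $q=0$ the pair decouples from the rotor. At $\epsilon=0$ the two rotor patches also decouple from each other, and $F(0,\nu^0;\Lambda,0)=0$.

Let $z_k(\theta)$ parametrize the contours. The linearization $A=\partial_\xi F$ is
\begin{equation}\label{A}
(Aw)_k=\partial_\theta\Big(-v_kw_k+\sum_l\gamma_l\int G\big(z_k(\theta)-z_l(\theta')\big)w_l(\theta')\rd\theta'\Big).
\end{equation}
For the constant skew form $S(w,w')=\sum\gamma_k\int w'_k\,\partial_\theta^{-1}w_k\rd\theta$, the form $S(Aw,w')$ is symmetric. That is,
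\begin{equation}\label{sympl}
S(Aw,w')+S(w,Aw')=0 .
\end{equation}
A subscript $0$ will denote values at $\xi=0$, $\nu=\nu^0$, $\epsilon=0$. Thus $Q_0(w)=-S_0(A_0w,w)$ is $Q$ on the pair, and is a positive multiple of the Fourier multiplier $1-1/|l|$ on each disc.

Let $e_1,\dots,e_8$ be the vectors $-\partial_{\nu_a}F$ at this point, that is, the normal velocities produced by varying $y$. Let $Z$ be their span, and let $Y$ be its $S_0$-orthogonal complement.

\begin{lemma}\label{lin}
We have $A_0Z\subset Z$ and $A_0^2Z=0$, and $S_0$ is non-degenerate on $Z$. On $Y$, the form $Q_0$ is equivalent to $\|\cdot\|_0^2$, and $A_0$ is $Q_0$-skew-adjoint and is an isomorphism from $Y\cap H^{s+1}$ to $Y\cap H^s$. Its eigenvalues $i\varpi$ on $Y$ satisfy $|\varpi|\ge\varpi_0>0$. If $\Pi_0$ is the spectral projection for $\varpi>0$, extended by zero on $Z$, then
\begin{equation}\label{action}
-iS_0(\Pi_0w,\overline{\Pi_0w})\gtrsim\|w\|_{-1}^2\qquad\text{for real }w\in Y .
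\end{equation}
\end{lemma}

\begin{proof}
Translations lie in the kernel of $A_0$. Rotating the pair or changing $P$ gives a travelling wave with a different velocity, so $A_0$ maps these two directions to translations.

Pairing by $S_0$ with the translations of the pair gives the variation of its impulse. This variation vanishes for translations, since the circulation is zero, and is an invertible function of the variations of $\beta$ and $P$. On a disc, $Z$ consists of the modes $l=\pm1$. Hence $S_0$ is non-degenerate on $Z$.

Elements of $Y$ do not change the impulse of the pair, and $Y$ contains no translation. So $Q_0$ is positive on $Y$, hence coercive. The operator $A_0$ is elliptic of order one, and by \eqref{sympl} it preserves $Y$ and is skew for $Q_0$. It is injective on $Y$ because $Q_0=-S_0(A_0\cdot,\cdot)$. This proves the spectral statements.

Finally, expand $\Pi_0w=\sum w_\varpi$ in eigenvectors. The left side of \eqref{action} is $\sum\varpi^{-1}Q_0(w_\varpi,\bar w_\varpi)$, which is at least $\frac12\varpi_0Q_0(A_0^{-1}w)$.
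\end{proof}

In the next lemma, all objects are polynomials in $\epsilon$ with coefficients smooth in $\Lambda\in\KK$. Estimates for functions hold in every $H^s$. Operators may lose derivatives: each of them, and each of their $\Lambda$-derivatives, is only required to be bounded from some $H^{s'}$ to any given $H^s$. Estimates for operators are understood in the same sense.

\begin{lemma}\label{series}{\bf (Expansions.)}
For every $N$ the following hold.

\noindent{\rm(i)} There are $\Xi=O(\epsilon)$ and $V=\nu^0+O(\epsilon)$ such that
\[
\DD\Xi=F(\Xi,V)+O(\epsilon^N),\qquad\text{where }\DD=(\mathcal BV)\cdot\partial_\Lambda .
\]
At $q=0$ the rotor components of $\Xi$ and $V$ depend only on $(\epsilon d,\epsilon)$. At $q=m=0$ the pair components of $\Xi$ and $V-\nu^0$ vanish.

\noindent Below, $A$ and $v_k$ are evaluated at $(\Xi,V)$.

\noindent{\rm(ii)} There are vectors $E_a=e_a+O(\epsilon)$ and scalars $c_{ab}$ with
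\[
\DD E_a=AE_a+\sum_bc_{ab}E_b+O(\epsilon^N).
\]

\noindent{\rm(iii)} There is an operator $\Pi=\Pi_0+O(\epsilon)$ with $\DD\Pi=[A,\Pi]+O(\epsilon^N)$.

\noindent{\rm(iv)} There are positive functions $\varrho_k(\theta)$ of mean one with $\DD\varrho_k+\partial_\theta(v_k\varrho_k)=O(\epsilon^N)$.
\end{lemma}

\begin{proof}
We expand in powers of $\epsilon$. The key point is that $\DD=O(\epsilon)$, so terms containing $\DD$ involve only coefficients already found.

(i) The coefficients of order $n$ must solve $A_0\Xi_n-\sum V_{n,a}e_a=$ known terms. By Lemma \ref{lin} there is a unique solution with $\Xi_n\in Y$. The last two assertions follow by induction. Indeed the equations and the splitting $Y\oplus Z$ decouple at $q=0$, the field $\DD$ is tangent to $\{q=0\}$ and to $\{q=m=0\}$, and $\zeta_P$ is an exact travelling wave.

(ii) At order zero, $A_0e_a+\sum c^0_{ab}e_b=0$ with $c^0$ nilpotent. At order $n$ we must solve
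\[
A_0E_{a,n}+\sum_bc^0_{ab}E_{b,n}+\sum_bc^n_{ab}e_b=\text{known terms}.
\]
This can be done with $E_{a,n}\in Y$, since $A_0$ is invertible on $Y$ and $c^0$ is nilpotent.

(iii) On $Y$, the group $e^{tA_0}$ preserves the norms $Q_0(A_0^s\,\cdot)^{1/2}$, which are equivalent to $\|\cdot\|_s$. On $Z$ it grows linearly. By Duhamel's formula, its $P$-derivatives lose finitely many derivatives and grow polynomially in $t$. Hence integration against a function $g(t)$ with finite absolute moments of all orders preserves our class of operators.

The projection $\Pi_0$ belongs to the class, since $\Pi_0=(1-A_0^2)\int g(t)e^{tA_0}\rd t$, where $(1+\varpi^2)\int g(t)e^{it\varpi}\rd t$ is a smooth function equal to $1$ for $\varpi\ge\varpi_0$ and to $0$ for $\varpi\le\varpi_0/2$.

Next choose $g$ so that $\int g(t)e^{it\varpi}\rd t$ is smooth and equals $1/(i\varpi)$ for $|\varpi|\ge\varpi_0/2$. If $L$ is off-diagonal with respect to $\Pi_0$, then so is
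\[
L^\sharp=\int g(t)e^{tA_0}Le^{-tA_0}\rd t,
\]
and evaluation between generalized eigenvectors gives $[A_0,L^\sharp]=L$.

Let $\mathfrak D=\DD-[A,\cdot\,]$, which is a derivation. Suppose that $\Pi^2-\Pi$ and $\mathfrak D\Pi$ are $O(\epsilon^n)$; this is true for $\Pi=\Pi_0$ and $n=1$. The leading coefficient $K$ of $\Pi^2-\Pi$ commutes with $\Pi_0$, and adding $\epsilon^n(1-2\Pi_0)K$ to $\Pi$ removes it. Let $L$ then be the leading coefficient of $\mathfrak D\Pi$. Applying $\mathfrak D$ to $\Pi^2-\Pi=O(\epsilon^{n+1})$ gives $\Pi_0L+L\Pi_0=L$, so $L$ is off-diagonal. Adding $\epsilon^nL^\sharp$ to $\Pi$ makes both errors $O(\epsilon^{n+1})$.

(iv) At order zero, $v_k$ does not vanish, and we take $\varrho_k$ proportional to $1/v_k$. At order $n$ we solve $\partial_\theta(v_{k,0}\varrho_{k,n})=$ a known function of mean zero. The constant of integration is chosen so that $\varrho_{k,n}$ has mean zero.
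\end{proof}

From now on $N=60$.

\begin{lemma}\label{conf}{\bf (Confinement.)}
Let $\epsilon$ be small, and let a solution start from $\xi=\Xi$, with $\Lambda\in\KK$. Until time $\epsilon^{-12}$, or until $\Lambda$ leaves $\KK$, there is a $C^1$ choice of $y(t)$, depending continuously on $y(0)$, such that
\[
\|\xi-\Xi\|_3+|\nu-V|\le\epsilon^{30}.
\]
\end{lemma}

\begin{proof}
Put $w=\xi-\Xi$, and determine $y(t)$ by the conditions $S(E_a,w)=0$. The derivative of these conditions with respect to $y$ is close to the invertible matrix $-S_0(e_a,e_b)$. So $y(t)$ is well defined while $w$ is small, and it depends continuously on the contours, hence on the data.

Choose $s_0\ge3$ so that $\Pi$ and $\partial_\Lambda\Pi$ are bounded from $H^{s_0-1}$ to $H^1$, and so that both estimates in Lemma \ref{series}(iii) hold between these spaces. Then take $s=48(s_0+1)$. We argue by continuity, assuming $\|w\|_s\le\epsilon^{30}$.

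\smallskip\noindent\emph{Modulation.} With $\varsigma=\nu-V$, equation \eqref{graph} gives
\[
\partial_tw=Aw-\sum_a\varsigma_a\big(e_a+O(\epsilon)\big)+R_1+R_2\,\partial_\theta w,
\]
where $R_2$ acts componentwise and
\[
\|R_1\|_s\lesssim\epsilon^{60}+|\varsigma|\,\|w\|_s,\qquad\|R_2\|_s\lesssim\|w\|_s+|\varsigma| .
\]
Differentiate $S(E_a,w)=0$. By \eqref{sympl} and Lemma \ref{series}(ii), the terms linear in $w$ cancel up to $O(\epsilon^{60})$. This leaves $|\varsigma|\lesssim\epsilon^{60}$. Therefore, with a new $R_1$,
\begin{equation}\label{weq}
\partial_tw=Aw+R_1+R_2\,\partial_\theta w,\qquad\|R_1\|_s\lesssim\epsilon^{60},\qquad\|R_2\|_s\lesssim\epsilon^{30}.
\end{equation}
Let $L$, $L_0$ and $H$ be the suprema up to the present time of $\|w\|_{-1}$, $\|w\|_{s_0}$ and $\|w\|_s$.

\smallskip\noindent\emph{The low norm.} By \eqref{weq} and Lemma \ref{series}(iii), $\partial_t(\Pi w)=A\Pi w+O(\epsilon^{60})$ in $H^0$. By \eqref{sympl}, the quantity $\mathcal N=-iS(\Pi w,\overline{\Pi w})$ therefore satisfies $|\dot{\mathcal N}|\lesssim\epsilon^{60}L_0$. It vanishes initially. The $Z$-component of $w$ is $O(\epsilon\|w\|_0)$, so \eqref{action} gives
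\begin{equation}\label{low}
L^2\lesssim\epsilon^{48}L_0+\epsilon L_0^2 .
\end{equation}

\smallskip\noindent\emph{The high norm.} On each contour use the variable $\tilde\theta=\int_0^\theta\varrho_k$ and the unknown $\tilde w_k=w_k/\varrho_k$. By Lemma \ref{series}(iv), the transport term in \eqref{A} becomes $-\bar v_k(t)\partial_{\tilde\theta}\tilde w_k$, with $\bar v_k$ independent of $\tilde\theta$, up to errors of the type in \eqref{weq}.

The kernels in \eqref{A} are $-\frac{\delta_{kl}}{2\pi}\log|\sin\frac12(\tilde\theta-\tilde\theta')|$ plus, modulo constants, uniformly smooth functions. So the linear operator is a skew-adjoint Fourier multiplier plus a bounded map from $H^{-1}$ to $H^s$. The usual commutator estimate for the term $R_2\partial_\theta w$ gives $\frac{\mathrm d}{\mathrm dt}\|\tilde w\|_s\lesssim L+\epsilon^{60}$. Hence
\begin{equation}\label{high}
H\lesssim\epsilon^{-12}(L+\epsilon^{60}).
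\end{equation}

\smallskip\noindent\emph{Conclusion.} Since $(s_0+1)/(s+1)<1/48$, interpolation and \eqref{high} give $L_0\lesssim\epsilon^{-1/4}(L+\epsilon^{60})$. Then \eqref{low} yields $L\lesssim\epsilon^{47}$, and \eqref{high} yields $H\lesssim\epsilon^{35}$. This improves the assumption and proves the lemma.
\end{proof}

\section{Kicks, loops and Theorem \ref{thm2}.}

Take $\kappa$ small, depending on $\delta$ and on the branch. Define $d_*$ by
\[
\frac{\kappa^2}{2\pi}\log d_*=E(\zeta_{P_1})-E(\zeta_{P_0}).
\]
Let $m=\epsilon^7$ and let $\epsilon\to0$. We use a family of initial data indexed by $\alpha_0\in\bbR$:
\[
\xi=\Xi,\quad P=P_0,\quad\beta=0,\quad d=1/\epsilon,\quad\alpha=\alpha_0,\quad X-z_0=-iR,
\]
where $R$ is the larger root of $mR^2-2P_0R+\frac12\kappa\epsilon^{-2}=0$. Place the origin at the centre of vorticity. The impulse is then zero, and the choice of $R$ makes the angular impulse $O(1)$. All estimates below are uniform in $\alpha_0$, and hold on the time interval of Lemma \ref{conf}.

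Let $z$ be the centroid of $\omega^b$, let $M=\int|x-z|^2\omega^b$, and put $\mathfrak e=\rho^{-1}+m$. By Lemmas \ref{series}(i) and \ref{conf}, the pair is $O(\mathfrak e)$-near to the moved $\zeta_P$, and
\begin{equation}\label{Xdot}
\dot X=W(P)e^{i\beta}+O(\mathfrak e),\qquad E(\omega^a)=E(\zeta_P)+O(\mathfrak e).
\end{equation}
We now redefine $P$ and $\beta$ by the exact relation $\int(x-X)\omega^a=iPe^{i\beta}$. This changes them by $O(\mathfrak e)$ and leaves \eqref{Xdot} valid.

The term of order $\epsilon$ in the rotor components of $V$ is the point vortex velocity. So there are smooth functions $g_1,g_2,g_3$ of $(\epsilon d,\epsilon)$ such that
\begin{equation}\label{rotor}
\begin{gathered}
\dot\alpha=\frac\kappa{\pi d^2}(1+\epsilon g_1)+O(\epsilon\mathfrak e),\qquad M=\frac{\kappa d^2}2\big(1+\epsilon g_2+O(\epsilon\mathfrak e)\big),\\
E(\omega^b)=\mathrm{const}-\frac{\kappa^2}{2\pi}\log d+\epsilon g_3+O(\mathfrak e).
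\end{gathered}
\end{equation}
Since $\xi=O(\epsilon)$, we also have $M=\frac12\kappa d^2+O(1)$ and $\int(x-z)^2\omega^b=Me^{2i\alpha}+O(1)$.

\begin{lemma}\label{loops}{\bf (The pair returns.)}
We have $\epsilon^{-2}\lesssim\rho\lesssim1/m$ and $z=O(1)$. Let $U=Xe^{-i\beta}$ and $b=M/2P$. There is a continuous angle $\vartheta$, with $\vartheta(0)=\pi+O(m)$, such that
\begin{gather}
U=-\frac{iP}m+i\Big(\frac Pm-b+O(1)\Big)e^{-i\vartheta},\label{circle}\\
\dot\vartheta=\frac{mW}P\big(1+O(\rho^{-1})\big),\qquad\dot P=O(\rho^{-2}),\qquad\dot\beta=\frac{mW}P+O(\rho^{-2}).\label{rates}
\end{gather}
\end{lemma}

\begin{proof}
Conservation of impulse and angular impulse gives
\[
2\kappa z+mX+iPe^{i\beta}=0,\qquad m|U|^2+2P\Im U+M+2\kappa|z|^2=O(1).
\]
As $M\asymp\epsilon^{-2}$, the second relation gives $\epsilon^{-2}\lesssim|X|\le2P/m$. The first then gives $z=O(1)$. Thus $\rho=|X|+O(1)$ and $\mathfrak e\lesssim1/\rho$. Completing the square gives \eqref{circle}, and in particular
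\begin{equation}\label{rho}
\rho\asymp\epsilon^{-2}+m^{-1}\operatorname{dist}(\vartheta,2\pi\mathbb Z).
\end{equation}

Let $u^a$ and $u^b$ be the velocities induced by $\omega^a$ and $\omega^b$. Then
\[
\frac{\mathrm d}{\mathrm dt}(mX+iPe^{i\beta})=\int u^b\omega^a=O(m\rho^{-1}+\rho^{-2})=O(\rho^{-2}).
\]
With \eqref{Xdot}, this gives the formulas for $\dot P$ and $\dot\beta$. It follows that
\begin{equation}\label{Udot}
\dot U=W-i\frac{mW}PU+O(\rho^{-1}).
\end{equation}
Differentiating the argument of $U+iP/m$, we obtain
\[
\dot\vartheta=\frac{mW}P+O\big(|\dot P\sin\vartheta|+m/\rho\big).
\]
By \eqref{rho}, the error is $O(m/\rho)$.
\end{proof}

Let $t_n$ be the time at which $\vartheta=2\pi n$. Let $t_{n+1/2}$ be the time at which $\vartheta=(2n+1)\pi$, with the convention $t_{1/2}=0$. Put
\[
\lambda=\log(\epsilon^2M),\qquad\lambda_n=\lambda(t_{n+1/2}),\qquad\phi_n=2(\alpha-\beta)(t_n).
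\]
These quantities depend continuously on $\alpha_0$. By \eqref{rates} and \eqref{rho}, each loop takes time comparable to $1/m$, and $\rho\asymp\epsilon^{-2}+|t-t_n|$ on $[t_{n-1/2},t_{n+1/2}]$.

\begin{lemma}\label{kick}{\bf (The kick.)}
We have $\dot\lambda=O(\rho^{-3})$ and
\[
\lambda_n-\lambda_{n-1}=\frac{8P\Omega^2}{W^3}e^{-2\Omega b/W}\sin\phi_n+o(\epsilon^4),
\]
where $\Omega=\kappa/(\pi d^2)$ and the coefficients are evaluated at $t_n$. The coefficient of $\sin\phi_n$ is comparable to $\epsilon^4$.
\end{lemma}

\begin{proof}
The rotor's own velocity conserves $M$, so $\dot M=2\Re\int(x-z)\,\overline{u^a}\,\omega^b$. Near the rotor $\overline{u^a}$ is holomorphic, its second derivative is $O(\rho^{-4})$, and
\[
(\overline{u^a})'(z)=\frac{Pe^{i\beta}}{\pi X^3}+O(m\rho^{-2}+\rho^{-4}).
\]
Expanding about $z$, we find
\[
\dot\lambda=\frac{2P}\pi\Re\frac{e^{2i(\alpha-\beta)}}{U^3}+O(m\rho^{-2}+\epsilon\rho^{-3}).
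\]
This is $O(\rho^{-3})$, and the error integrates over a loop to $O(\epsilon^5)$.

For fixed $K$, the times $|t-t_n|\ge K\epsilon^{-2}$ contribute $O(K^{-2}\epsilon^4)$. At the remaining times, \eqref{rotor}--\eqref{Udot} give
\[
U=W(t-t_n)-ib+o(\epsilon^{-2}),\qquad2(\alpha-\beta)=\phi_n+2\Omega(t-t_n)+o(1).
\]
Let $\epsilon\to0$ and then $K\to\infty$. The formula follows from
\[
\int_{-\infty}^\infty\frac{e^{2i\Omega t}}{(Wt-ib)^3}\rd t=-\frac{4\pi i\,\Omega^2}{W^3}e^{-2\Omega b/W}.
\]
Finally, $\Omega\asymp\epsilon^2$ and $\Omega b=\kappa^2/(4\pi P)+o(1)$.
\end{proof}

Let $\mathcal J=[\log(\kappa/2),\ \log(\kappa/2)+2\log d_*]$. The initial value of $\lambda$ is within $o(1)$ of the left endpoint of $\mathcal J$.

\begin{lemma}\label{phase}{\bf (The phase.)}
While $\lambda$ stays in a small neighbourhood of $\mathcal J$, the point $\Lambda$ does not leave $\KK$. There is a smooth function $f$ on this neighbourhood, independent of $\alpha_0$, with $f\asymp1$ and $-f'\asymp1$, such that
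\[
\phi_{n+1}-\phi_n=4\pi\epsilon^{-5}f(\lambda_n)+O(1).
\]
\end{lemma}

\begin{proof}
The interaction energy of pair and rotor is $O(\rho^{-1}\log\frac1m)$. Conservation of energy, \eqref{Xdot} and \eqref{rotor} therefore give
\begin{equation}\label{Phat}
P=\hat P(\lambda)+O\Big(\rho^{-1}\log\frac1m\Big),\qquad\hat P'=\frac{\kappa^2}{4\pi W(\hat P)}+O(\epsilon).
\end{equation}
Here $\hat P$ is smooth and independent of $\alpha_0$. By the choice of $d_*$, it takes the values $P_0+o(1)$ and $P_1+o(1)$ at the endpoints of $\mathcal J$. Since also $q=O(\epsilon)$, the first assertion follows.

By \eqref{rotor}, $\dot\alpha=\epsilon^2\hat\Omega(\lambda)+O(\epsilon/\rho)$, where $\hat\Omega=\frac{\kappa^2}{2\pi}e^{-\lambda}+O(\epsilon)$ in $C^1$. Put $f=\hat\Omega\hat P/W(\hat P)$. Then
\[
(\log f)'=-1+\frac{\kappa^2}{4\pi W}\frac{\mathrm d}{\mathrm dP}\log\frac PW+O(\epsilon),
\]
which is at most $-\frac12$ because $\kappa$ is small.

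On $[t_n,t_{n+1}]$, Lemma \ref{kick} gives $\lambda=\lambda_n+O(\rho^{-2})$. So, by \eqref{rates},
\[
\frac{\mathrm d\alpha}{\mathrm d\vartheta}=\frac{\epsilon^2}m\Big(f(\lambda_n)+O\Big(\frac1{\epsilon\rho}\Big)\Big).
\]
Over one loop, $\int\rho^{-1}\rd\vartheta\lesssim m\log\frac1m$ and $\beta$ changes by $O(1)$. Integrating gives the result.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}.}
Put $\Phi_n=4\pi\epsilon^{-5}f(\lambda_n)$. By Lemmas \ref{kick} and \ref{phase},
\begin{equation}\label{map}
\phi_{n+1}-\phi_n=\Phi_n+O(1),\qquad\Phi_n-\Phi_{n-1}=-\epsilon^{-1}\big(k_n\sin\phi_n+o(1)\big),
\end{equation}
where $k_n\ge k_*$ for a constant $k_*>0$. Up to $O(1)$, the number $\Phi_0$ is independent of $\alpha_0$. Fix one of its values $\Phi_0^*$, and put $\Phi_n^*=\Phi_0^*-nk_*/(2\epsilon)$.

We construct nested closed intervals $I_n$ of values of $\alpha_0$, and integers $p_n$, such that
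\[
\phi_n(I_n)=[2\pi p_n,\ 2\pi p_n+\pi/2],\qquad|\Phi_{n-1}-\Phi^*_{n-1}|\le C_0\ \text{ on }I_n,
\]
with $C_0$ independent of $n$ and $\epsilon$. The first interval exists because $\phi_1-2\alpha_0$ is a bounded continuous function of $\alpha_0$.

Suppose that $I_n$ has been found. At a point of $I_n$ where $\phi_n=2\pi p_n$, \eqref{map} gives
\[
\phi_{n+1}=2\pi p_n+\Phi^*_{n-1}+o(1/\epsilon).
\]
At a point where $\phi_n=2\pi p_n+\pi/2$, it gives
\[
\phi_{n+1}\le2\pi p_n+\Phi^*_{n-1}-k_*/\epsilon+o(1/\epsilon).
\]
Choose $p_{n+1}$ with $|2\pi(p_{n+1}-p_n)-\Phi_n^*|\le\pi$. The interval $[2\pi p_{n+1},2\pi p_{n+1}+\pi/2]$ lies between these two values of $\phi_{n+1}$. By continuity it is the image of a closed subinterval $I_{n+1}\subset I_n$. On $I_{n+1}$, the first equation of \eqref{map} gives $\Phi_n=\Phi_n^*+O(1)$, with a constant that does not involve $C_0$. This completes the inductive step.

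Along the construction, $\lambda_n$ increases by amounts comparable to $\epsilon^4$. We stop when it is within $O(\epsilon^4)$ of the right endpoint of $\mathcal J$, which takes $O(\epsilon^{-4})$ loops. The elapsed time $T$ is $O(\epsilon^{-11})$ and $\Lambda$ has stayed in $\KK$, so Lemma \ref{conf} applies throughout. By \eqref{Phat}, $P(T)=P_1+o(1)$.

After a translation taking $X(0)$ to $0$, assertions (i)--(iii) hold for small $\kappa$ and $\epsilon$. For the opposite drift, use the solution $\omega(T-t,-x_1,x_2)$, composed with a rigid motion.
\hfill\qedsymbol

\section{Branches of pairs and Theorems \ref{thm1} and \ref{thm3}.}

\noindent{\bf Proof of Theorem \ref{thm3}.}
Consider two nearly circular patches centred at $(0,\pm\ell/2)$. The steady equations in the symmetric class are smooth in $1/\ell$ up to $0$. At $1/\ell=0$ their linearization is the multiplier $\frac12(1-1/|l|)$, and the mode $|l|=1$ is accounted for by $W$. As in \cite{HM}, the implicit function theorem gives a smooth family of step pairs, with $W\sim1/(2\ell)$ and $\mathrm dP/\mathrm d\ell\to\pi$.

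As $\ell\to\infty$, the form $Q$ converges in norm to the sum of the forms of two discs. The limit is non-negative, and its kernel consists of independent translations of the two discs. Among these, only the common translations satisfy $\int x\rd\sigma=0$, and common translations lie in the kernel of $Q$ for every $\ell$. So the pairs are Kelvin-stable for large $\ell$.
\hfill\qedsymbol

\medskip

For Lamb's pair we need branches that start arbitrarily close to $\omega_L$ and whose length stays bounded below. The danger is that the outermost contour may hit the separatrix. Part (ii) of the next lemma will show that it moves away from the separatrix as $P$ increases.

For $\sigma\in L^2(B)$ with $\int\sigma=0$, let $Q_L(\sigma)=j^{-2}\int\sigma^2-\int\sigma\,\GG\sigma$.

\begin{lemma}\label{lamb}
{\rm(i)} If $\int x\,\sigma=0$, then $Q_L(\sigma)\ge0$, with equality only on the span of $\partial_1\omega_L$, $\partial_2\omega_L$ and $J_0(jr)$.

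\noindent{\rm(ii)} If $\sigma$ is symmetric, $\int x_2\sigma=1$, $\int\omega_L\sigma=0$ and $W'\le-Q_L(\sigma)$, then
\[
\int_0^\pi\frac{(\GG\sigma-W'x_2)(e^{i\phi})}{\sin\phi}\rd\phi\ge0.16 .
\]
\end{lemma}

\begin{proof}
(i) This is a separation of variables, as in \cite{LSZ,NV}. In angular mode $l$, the eigenfunctions of $\GG$ on $B$ are $J_l(kr)$, with eigenvalue $k^{-2}$. For $l\ge1$ and no constraint, $k$ is determined by $J_{l-1}(k)=0$. Under our constraints, $k$ is determined by $J_1(k)=0$ for $l=0$, and by $J_2(k)=0$ for $l=1$. Hence $k\ge j$, with equality only for $J_0(jr)$, $J_2(jr)\cos2\phi$ and $J_2(jr)\sin2\phi$. These span the stated space.

(ii) Symmetric functions contain only odd modes. For these, under the constraint in (i), $k$ is at least the first zero $j'=5.1356\ldots$ of $J_2$. Put $c_L=1-(j/j')^2>0.44$ and $\sigma'=\sigma-\omega_L/2\pi$. Then $\int x\,\sigma'=0$ and $\|\sigma'\|_{L^2}^2=\|\sigma\|_{L^2}^2+j^2/2\pi$. Since $Q_L(\omega_L,\cdot)=-\int x_2\,\cdot$, we have
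\[
Q_L(\sigma)=-\frac1{2\pi}+Q_L(\sigma')\ge-\frac1{2\pi}+\frac{c_L}{2\pi}+\frac{c_L}{j^2}\|\sigma\|_{L^2}^2 .
\]
Expand $\GG\sigma$ on the unit circle, and use $\int_0^\pi\sin l\phi/\sin\phi\rd\phi=\pi$ for odd $l$. The integral in (ii) equals $\frac12+\frac12\int\sigma\Theta-\pi W'$, where
\[
\Theta=\sum_{l=3,5,\dots}\frac{r^l\sin l\phi}l,\qquad\|\Theta\|_{L^2(B)}^2=\frac\pi2\sum_{l=3,5,\dots}\frac1{l^2(l+1)}<\frac\pi{40}.
\]
It is therefore at least
\[
\frac{c_L}2-\frac12\|\Theta\|_{L^2}\|\sigma\|_{L^2}+\frac{\pi c_L}{j^2}\|\sigma\|_{L^2}^2\ge\frac{c_L}2-\frac{j^2}{640\,c_L}>0.16 .\qedhere
\]
\end{proof}

In the closed upper half-plane, $\Psi_L$ has three critical points: a maximum on the $x_2$-axis, with value $t_L$, and the saddles $\pm1$. Their Hessians $H_*$ are non-degenerate. Fix small numbers $\epsilon_1$ and then $r_1$. For a symmetric $\zeta$ supported in $B_2$, and $\Psi=\GG\zeta-Wx_2$, consider two conditions:

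\smallskip
\noindent(a) $\|\zeta-\omega_L\|_{L^\infty}+|W-1|\le\delta_0$;

\noindent(b) near each of the three points, and on the same coordinate axis, $\Psi$ has a critical point $x_*$ such that $|\nabla\Psi(x)-H_*(x-x_*)|\le\epsilon_1|x-x_*|$ for $|x-x_*|\le r_1$.

\smallskip
\noindent Under (a), $\Psi$ is $C^1$-close to $\Psi_L$, and critical points on the axes exist by symmetry. We call $\mathrm dl/|\nabla\Psi|$ the \emph{time measure} on a level curve.

\begin{lemma}\label{geom}
{\rm(i)} Suppose that {\rm(a)} and {\rm(b)} hold with $\delta_0$ small, and let $\bar t$ be the maximum of $\Psi$ in the upper half-plane. For $0<t<\bar t$, the level set $\{\Psi=t\}$ in that half-plane is a single closed curve. Its total time $\mathcal T(t)$ satisfies $1\lesssim\mathcal T(t)\lesssim\log(2+1/t)$, and its time in any disc of radius $r$ is $O\big(r/\sqrt{t(\bar t-t)}\big)$.

\noindent{\rm(ii)} Suppose that $|\zeta(x)-\zeta(x_*)|\le C_1|x-x_*|$ at the three critical points, and that {\rm(a)} holds with $\delta_0$ small in terms of $C_1$. Then {\rm(b)} holds with $\epsilon_1/2$ in place of $\epsilon_1$.
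\end{lemma}

\begin{proof}
(i) The only critical point in $\{\Psi>0,\ x_2>0\}$ is the maximum, so each level set is a single curve. Away from the three points, the estimates follow from $C^1$-closeness.

Near the maximum, (b) shows that $|x-x_*|\asymp\sqrt{\bar t-t}$, and that the polar angle about $x_*$ increases along the flow at a rate comparable to $1$. Near the right-hand saddle, (b) shows that $|x-x_*|\gtrsim\sqrt t$, and that $x_1+x_2$ increases along the flow in $\{\Psi>0\}$ at a rate comparable to $|x-x_*|$. The other saddle is its mirror image. The estimates follow.

(ii) The function $g=\zeta-\omega_L$ satisfies $|g(x)-g(x_*)|\lesssim\min(\delta_0,|x-x_*|)$. The pointwise Dini estimate for the Newtonian potential gives
\[
|\nabla\GG g(x)-\nabla\GG g(x_*)|\lesssim\delta_0\log(1/\delta_0)\,|x-x_*| .
\]
Since $\Psi_L\in C^2$, the assertion follows.
\end{proof}

\begin{lemma}\label{branch}
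There is $\delta_1>0$ such that, for all small $\tau>0$, there is a branch $\zeta_P$, $P_0\le P\le P_0+\delta_1$, supported in $B_2$ and with jumps $\pm j^2\tau$, for which $\|\zeta_{P_0}-\omega_L\|_{L^\infty}=O(\tau^{3/4})$ and $\zeta_{P_0}$ is supported in $B_{1+O(\tau)}$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\tau$. Let $n$ be the integer part of $(t_L-\tau^{3/4})/\tau$. We consider symmetric vorticities which, in the upper half-plane, have the form
\begin{equation}\label{form}
\zeta=j^2\tau\sum_{i=1}^n1_{\{\Psi>t_i\}},\qquad0<t_1<\dots<t_n .
\end{equation}

\smallskip\noindent\emph{Step 1: the first pair.} Take $t_i=i\tau$, $W=1$ and $\Psi=\Psi_L+\varphi$. Let $\varphi$ be symmetric, with $\|\varphi\|_{C^1(\bar B_2)}\le C_2\tau$, and let $\zeta[\varphi]$ be given by \eqref{form} in $B_2$. We must solve
\[
\varphi-j^2\GG(1_B\varphi)=\GG\big(\zeta[\varphi]-\omega_L-j^21_B\varphi\big).
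\]
The operator on the left is invertible on symmetric functions, because $J_{l-1}(j)\ne0$ for odd $l$.

The bracket on the right has three parts. It is $O(\tau)$ in the bulk, it is $O(\tau^{3/4})$ on a set of area $O(\tau^{3/4})$ around the extrema, and it is $O(C_2\tau)$ on a set of area $O(C_2\tau)$ near $\{\Psi_L=0\}$. For small $\tau$, its $L^3$ norm is thus $O(\tau)$, with a constant independent of $C_2$. It depends continuously on $\varphi$, since $|\nabla\Psi|\gtrsim\sqrt\tau$ on the level sets involved.

Schauder's theorem gives a solution. For it, $\Psi<0$ in the upper half-plane outside $B_{1+O(\tau)}$. This is the step pair $\zeta_{P_0}$. It has the stated properties, and it satisfies (b) by Lemma \ref{geom}(ii). By Lemma \ref{geom}(i), the areas $a_i$ enclosed by its contours satisfy $a_i-a_{i+1}\gtrsim\tau$ and $a_n\gtrsim\tau$.

\smallskip\noindent\emph{Step 2: admissible pairs.} Call a step pair of the form \eqref{form} \emph{admissible} if it has these same areas $a_i$, satisfies (a) and (b), and has $t_1\ge\tau$. The area of $\{\Psi>t\}$ has derivative $-\mathcal T(t)$. So Lemma \ref{geom}(i) gives
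\begin{equation}\label{levels}
\bar t-t_i\gtrsim(n+1-i)\tau,\qquad t_i\log(2+1/t_i)\gtrsim i\tau .
\end{equation}
Hence $|\zeta(x)-\zeta(x_*)|\lesssim|x-x_*|$ at the critical points. By Lemma \ref{geom}(ii), (b) holds with $\epsilon_1/2$ if $\delta_0$ is small.

Let $\mu$ be $j^2\tau$ times the sum of the time measures of all $2n$ contours. Then $\nabla\zeta=\mu\nabla\Psi$. By \eqref{levels} and Lemma \ref{geom}(i), every disc of radius $r$ has $\mu$-measure $O(r)$. A variation can be written $\sigma=g\mu$, where $g$ has $\mu$-mean zero on each contour. With $\|g\|^2=\int g^2\rd\mu$, we have
\[
Q=\|g\|^2-\int\GG\sigma\rd\sigma .
\]
Discs of radius $r$ have $|\sigma|$-measure $O(r^{1/2}\|g\|)$, so $\|\GG\sigma\|_{C^{1/4}(B_2)}\lesssim\|g\|$.

Consider any sequence of admissible pairs with $\tau,\delta_0\to0$, and variations with $\|g\|$ bounded. Any weak limit $\mu_\infty$ of $\mu$ has no atoms and satisfies $\mu_\infty\nabla\Psi_L=\nabla\omega_L$. Hence $\mu\rightharpoonup j^21_B$. Along a subsequence, $\sigma\rightharpoonup\sigma_\infty\in L^2(B)$ and $\GG\sigma\to\GG\sigma_\infty$ uniformly on $B_2$. Moreover,
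\begin{equation}\label{limit}
Q_L(\sigma_\infty)\le\liminf Q,\qquad\int_{B\cap\{\pm x_2>0\}}k(\Psi_L)\,\sigma_\infty=0\quad\text{for all continuous }k .
\end{equation}

We claim that, for small $\tau$ and $\delta_0$, there are constants $c,C>0$ with
\begin{equation}\label{coer}
Q\ge c\|g\|^2-C\Big|\int x\rd\sigma\Big|^2\qquad\text{whenever }\int g\nabla\Psi\rd\mu=0 .
\end{equation}
Otherwise there is a sequence as above with $\|g\|=1$, $\limsup Q\le0$ and $\int x\rd\sigma\to0$. Then $\int\sigma_\infty\GG\sigma_\infty\ge1$, so $\sigma_\infty$ is a non-zero element of the space in Lemma \ref{lamb}(i).

The translations satisfy the second condition in \eqref{limit}. The function $J_0(jr)$ does not, since it is non-zero at the maximum of $\Psi_L$. So $\sigma_\infty$ is a translation, contradicting the orthogonality condition. This proves \eqref{coer}. In particular, admissible pairs are Kelvin-stable.

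\smallskip\noindent\emph{Step 3: the tangent to the branch.} Let a dot denote $\mathrm d/\mathrm dP$ along the branch through an admissible pair. Then $\sigma=\dot\zeta=g\mu$ is symmetric, $\int x_2\rd\sigma=1$, and $\dot\Psi=\GG\sigma-\dot Wx_2$. On the $i$th upper contour $g=\dot\Psi-\dot t_i$, so $\dot t_i$ is the time mean of $\dot\Psi$ on that contour.

Multiplying by $g$ and integrating gives $Q=-\dot W$. Multiplying instead by $x_2$ minus its contour means, whose norm is bounded below, gives $|\dot W|\lesssim\|g\|$. The orthogonality in \eqref{coer} holds by symmetry. Hence
\begin{equation}\label{tangent}
\|g\|+|\dot W|+\|\dot\Psi\|_{C^{1/4}(B_2)}+\max_i|\dot t_i|\lesssim1 .
\end{equation}

Next we show that $\dot t_1>0$ for small $\tau$ and $\delta_0$. Take a sequence as in Step 2, with $\dot W\to W'$. Then $t_1\to0$, and the outermost upper contour tends to the boundary of the upper half-disc. Since $\dot\Psi$ is odd, $|\dot\Psi|\lesssim x_2^{1/4}$.

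By the proof of Lemma \ref{geom}(i), the parts of the contour within distance $r$ of the saddles contribute $O(r^{1/4})$ to the time integral of $\dot\Psi$. The rest of the part along the $x_1$-axis contributes $o(1)$. On the unit circle, $|\nabla\Psi_L|=2\sin\phi$. Therefore
\[
\mathcal T(t_1)\,\dot t_1\longrightarrow\int_0^\pi\frac{(\GG\sigma_\infty-W'x_2)(e^{i\phi})}{2\sin\phi}\rd\phi .
\]
By \eqref{limit}, $\sigma_\infty$ and $W'$ satisfy the hypotheses of Lemma \ref{lamb}(ii). So the limit is at least $0.08$, as required.

\smallskip\noindent\emph{Step 4: continuation.} Fix $\delta_0$ small, and continue $\zeta_{P_0}$ towards larger $P$ by Lemma \ref{ift}. As long as the pairs are admissible, \eqref{tangent} bounds the changes in $W$, $\Psi$ and $t_i$. By \eqref{form},
\[
\|\zeta_P-\omega_L\|_{L^\infty}+|W-1|\lesssim\tau^{3/4}+(P-P_0).
\]
So there is $\delta_1>0$, independent of $\tau$, such that (a) holds with $\delta_0/2$ for $P\le P_0+\delta_1$. The support then stays in $B_{3/2}$.

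The condition $t_1\ge\tau$ persists by Step 3. Condition (b) persists by its improvement in Step 2, because $\Psi$ is smooth near the critical points, where $\zeta$ is constant.

For fixed $\tau$, the levels $t_i$ stay apart, since the areas are fixed and the periods $\mathcal T$ are bounded. Also $|\nabla\Psi|$ is bounded below on the contours. They are therefore disjoint and bounded in every $H^s$, by the remark after Lemma \ref{smooth}, and limits of admissible pairs are admissible. So the branch reaches $P_0+\delta_1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.}
Given $\delta$, choose $\tau$ small in Lemma \ref{branch}. Apply Theorem \ref{thm2} to this branch, with a tolerance much smaller than $\delta$, $\tau$, $\delta_1$ and the distances between the contours. The initial vorticity is then within $\delta/2$ of $\omega_L$ in $L^1\cap L^\infty$, and its support has area less than $\pi+\delta/2$.

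At time $T$, the pair $\omega^a$ is supported in a disc $D$ of radius $3$. Its first moment about the centre of $D$ has modulus at least $2\pi+\delta_1/2$. Let $D'$ be the concentric disc of radius $5$, which does not meet $\omega^b$.

If the support of $\omega_L\circ R$ misses $D$, then $\|\omega(T)-\omega_L\circ R\|_{L^1(D')}\ge\|\omega^a(T)\|_{L^1}\gtrsim1$. Otherwise this support lies in $D'$. Its first moment has modulus $2\pi$ about any point, so
\[
\|\omega(T)-\omega_L\circ R\|_{L^1(D')}\ge\delta_1/10 .
\]
H\"older's inequality gives a lower bound in every $L^p$ that is independent of $\delta$.

It remains to adjust the data. Add two weak discs of small area, centred at $x_0\pm L$, that cancel the total circulation, and choose $x_0$ to make the impulse equal to that of $\omega_L$. Velocities are uniformly bounded, so on $[0,T]$ these discs stay remote and induce a velocity $O(1/L)$ near the rest of the vorticity.

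Finally, mollify the data with a radial kernel. This preserves circulation and impulse, and it preserves closeness in $L^\infty$ because $\omega_L$ is continuous. By the stability of Yudovich solutions on bounded time intervals \cite[Chapter 8]{MB}, the two modifications change $\omega(T)$ arbitrarily little in $L^1(D')$ when $L$ is large and the mollification is fine.
\hfill\qedsymbol

\section{Further Remarks.}

The data in Theorem \ref{thm1} are close to the steady pair in the sense used in \cite{BNL}: they are close in $L^2$, their impulse is the same, and their support has nearly the same area. They are also small in $L^\infty$, and the velocity they add is uniformly small. The instability does not come from the pair turning or changing speed within its own symmetry class, since the shape and impulse of the pair itself change by a fixed amount.

The proof has limitations. The rotor is very far from the pair, so the perturbation is not small in kinetic energy or in weighted norms such as $\int|x||\omega_0-\omega_L|$. The time $T$ is at least exponentially large in $1/\kappa$, and we make no claim about the shortest time of instability. Whether Lamb's pair is stable, modulo rigid motions, under small perturbations supported in a fixed disc remains open. It would also be interesting to know whether every energy-maximizing pair of \cite{BNL} can be approximated by Kelvin-stable branches whose length is bounded below. By Theorem \ref{thm2}, any pair with this property is unstable.

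\end{document}
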